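\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}

\title[Scalar-plus-compact inside an unconditional basis]{A scalar-plus-compact subspace of a space with an unconditional basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\N}{\mathbb N}
\newcommand{\ku}{\mathcal}
\newcommand{\eps}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\tnorm}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\supp}{supp}

\newtheorem{thm}{Theorem}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{souslemme}[thm]{Sublemma}
\newtheorem{defi}[thm]{Definition}

\begin{document}

\begin{abstract}
We construct an infinite dimensional uniformly convex Banach space that embeds
into a space with an unconditional basis and on which every bounded operator is
a compact perturbation of a multiple of the identity. Such a space cannot have
the approximation property, and the proof exploits this. A coding argument
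shows that all operators are diagonal plus compact, and the trace argument of
Enflo and Davie then forces the diagonal to converge.
\end{abstract}

\maketitle

\section{Introduction}
The main consequence of Gowers' Ramsey theorem for block sequences
\cite{gowers}, and of its exact version due to C. Rosendal \cite{exact}, is
that every infinite dimensional Banach space has a subspace that either has an
unconditional basis or is hereditarily indecomposable. This is usually read as
a dichotomy between many operators and few operators. We show that the
strongest of the usual few operators properties already occurs inside spaces of
the first kind:

\smallskip

{\em There is a reflexive space with an unconditional basis having an infinite
dimensional superreflexive subspace $X$ on which every operator is scalar plus
compact.}

\smallskip

The first scalar-plus-compact space was constructed by S. A. Argyros and R. G.
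Haydon \cite{AH}, and a reflexive one has recently appeared in \cite{refl}. Both
are hereditarily indecomposable. The question of how much unconditionality is
compatible with having few operators goes back to H. P. Rosenthal. In answer to
him, Argyros and A. Manoussakis \cite{AM} built an unconditionally saturated
space whose operators are scalar plus strictly singular. Later, Manoussakis, A.
Pelczar-Barwacz and M. \'Swi\c{e}tek \cite{MPS} obtained an unconditionally
saturated $\ku L_\infty$-space with the scalar-plus-compact property.

Embedding into a space with an unconditional basis is a much stronger
requirement. By a theorem of W. B. Johnson and B. Zheng \cite{JZ}, for separable
reflexive spaces it means that every normalised weakly null tree has an
unconditional branch. So unconditionality is enforced on the whole space by the
first player of the infinite asymptotic game. It also meets two classical
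obstructions. A non-reflexive subspace of a space with an unconditional basis
contains a complemented copy of $c_0$ or $\ell_1$, which excludes the $\ku
L_\infty$ methods. And M. Feder \cite{feder} proved that, on an infinite
dimensional reflexive subspace with the approximation property, the compact
operators are uncomplemented in the bounded operators. So no construction that
produces a space with a Schauder basis can succeed.

Our proof has three steps. We first build a uniformly convex space $U$ with an
unconditional finite dimensional decomposition, in which operators
asymptotically preserve blockwise orthogonality between vectors and
functionals. This uses the coding of B. Maurey and Rosenthal \cite{MR}, as
developed in \cite{GM,hyperplane}, together with growth constraints of the kind
introduced by E. Odell and Th. Schlumprecht \cite{OS} and developed by Argyros
and P. Motakis \cite{AMo}. The idea of obtaining uniform convexity of a coded
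norm from complex interpolation is due to V. Ferenczi \cite{ferenczi}; here we
interpolate once at each scale. Next, we show that if a subspace contains a large
enough part of every block, then all operators from it into $U$ are diagonal
plus compact. This is the step that allows us to work in a space with no
decomposition of its own. We find approximate eigenvectors in the blocks and use
G. Ya. Lozanovskii's factorisation \cite{loz} to compare arbitrary vectors with
these. Finally, we tie consecutive blocks together by A. M. Davie's version
\cite{davie} of P. Enflo's construction \cite{enflo}, which leaves only the
convergent diagonals.

\section{Notation}
Let $\N=\{1,2,\ldots\}$. Fix real numbers $2<r<q$ and let $r'$ be the conjugate
exponent of $r$. Fix also disjoint non-empty finite sets $\Lambda_n$, which are
arbitrary until Section \ref{final}. Put $F_n=\ell_r(\Lambda_n)$ and let $E$ and
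$E'$ be the algebraic direct sums of the $F_n$ and of the $F_n^*$ respectively.
The $\ell_r$-norm on $E$ is denoted by $\norm\cdot_\om$. Scalars are complex
until the end of Section \ref{norm} and real from there on.

For $x=(x_n)$ in $E$ or $E'$, let $\supp x=\{n\mid x_n\neq0\}$. The notations
$x<y$ and $k<x$, and the term {\em block sequence}, refer to these supports. We
write $E_I$ for the space of vectors supported in $I\subseteq\N$. A {\em
multiplier} is a bounded scalar sequence $D=(d_n)$, acting by $Dx=(d_nx_n)$. For
a functional $f$ and a vector $x$, set
$$
f\cdot x=\big(f_n(x_n)\big)_{n\in\N}\qquad\text{and}\qquad
[f,x]=\sum_n|f_n(x_n)|.
$$
Operations on scalar sequences are pointwise, and $\nu(A)=\sum_{n\in A}\nu_n$
when $\nu\geq0$.

A norm on $E$ is {\em regular} if $\norm{\bar x}=\norm x$ and
$\norm{Dx}\leq\sup_n|d_n|\,\norm x$ for all $x$ and $D$. For such a norm,
$[f,x]\leq\norm f\norm x$. Moreover, real vectors are normed by real functionals
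and conversely.

We need the following facts on complex interpolation of finite dimensional
spaces \cite[Chapters 4 and 5]{BL}. The norm of $x$ in $[X_0,X_1]_\eps$ is at
most $\norm x_{X_0}^{1-\eps}\norm x_{X_1}^\eps$. A linear map with norms $M_0$
and $M_1$ at the endpoints has norm at most $M_0^{1-\eps}M_1^\eps$ between the
interpolated spaces. And, isometrically,
$$
[\ell_s^N(X_0),\ell_t^N(X_1)]_\eps=\ell_u^N([X_0,X_1]_\eps),\qquad
\frac1u=\frac{1-\eps}s+\frac\eps t.
$$
Two regular norms on $E$ are interpolated on each $E_I$ with $I$ finite. The
results are coherent, since the projections $1_I$ are contractive, and they
define a regular norm on $E$.

\section{Legal sequences and the norm}\label{norm}
Set $N_0=2$. Given $N_{j-1}$, choose first $\eps_j>0$ and then an integer $N_j$
such that
$$
\eps_j\leq2^{-j}(1-r/q),\qquad N_{j-1}^{\eps_j}\leq2^{2^{-j}},\qquad
m_j:=N_j^{\eps_j/r'}\geq N_{j-1}^3.
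$$
Put also
$$
\mu_j=m_jN_j^{1/r},\qquad c_j=\frac{\mu_j}{2N_j}=\frac12N_j^{-(1-\eps_j)/r'},
\qquad\delta_j=\sum_{i\geq j}\eps_i.
$$
Thus $N_j\geq m_j\geq4N_{j-1}$ and, as $\eps_j\leq\frac12$, we have
$2c_j\leq1/m_j$.

Let $Q\subseteq E'$ be the countable set of functionals whose coordinates lie in
the real field generated by the $c_j$. Fix an injection $\sigma$ from the set of
tuples $(j,g_1,\ldots,g_t)$, where $j\in\N$, $t\geq0$ and $g_s\in Q$, into the
even numbers, such that $\sigma(j,g_1,\ldots,g_t)$ exceeds $j$ and all elements
of the supports of the $g_s$.

\begin{defi}\label{legal}
Let $(\norm\cdot_j)_{j\in\N}$ be regular norms on $E$ and let $V_j\subseteq E'$
be their dual unit balls.
\begin{itemize}
\item[(a)] A block sequence $(f_1,\ldots,f_d)$ of non-zero functionals is {\em
$j$-admissible} if $d\leq N_j$, all $f_i$ belong to $V_{j+1}$, and $f_i\in
V_{\max\supp f_{i-1}}$ for $i>1$.
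\item[(b)] For $l$ even, $W_l$ is the set of all $c_l\sum_if_i$ with $(f_i)$
$l$-admissible.
\item[(c)] A $j$-admissible sequence $(f_i)$ is {\em $j$-legal} if either $j$ is
even, or $j$ is odd and $f_i\in Q\cap W_{\sigma(j,f_1,\ldots,f_{i-1})}$ for all
$i$.
\end{itemize}
Finally, we set
$$
\tnorm x_j=\max\Big\{\norm x_{j+1},\
\sup\Big\{\sum_i[f_i,x]\;\Big|\;(f_i)\text{ is $j$-legal}\Big\}\Big\}.
$$
\end{defi}

\begin{lemme}\label{fixed}
There are regular norms $(\norm\cdot_j)_{j\in\N}$ such that
$\norm\cdot_j=\big[\norm\cdot_{j+1},\tnorm\cdot_j\big]_{\eps_j}$ and
\begin{equation}\label{limit}
\norm x_\om\leq\norm x_j\leq|\supp x|^{\delta_j}\norm x_\om
\end{equation}
for all $j$ and $x$.
\end{lemme}

\begin{proof}
The sequences of regular norms satisfying (\ref{limit}), ordered pointwise, have
a least element and are closed under suprema. They therefore form a complete
lattice. For any such sequence, $\tnorm\cdot_j$ is regular, since the set of
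$j$-legal sequences is invariant under conjugation. Also
$$
\norm x_{j+1}\leq\tnorm x_j\leq|\supp x|\,\norm x_{j+1},
$$
as at most $|\supp x|$ terms of a block sequence meet $\supp x$. So the
interpolated norm of $x$ lies between $\norm x_{j+1}$ and $|\supp
x|^{\eps_j}\norm x_{j+1}$, and the sequence of interpolated norms again belongs
to the lattice. This self-map of the lattice is increasing, because larger norms
have larger dual balls and hence more legal sequences. By the Knaster--Tarski
theorem, it has a fixed point.
\end{proof}

We fix these norms and write $\norm\cdot=\norm\cdot_1$. Observe that
$\norm\cdot_{j+1}\leq\norm\cdot_j\leq\tnorm\cdot_j$, so that $V_1\supseteq
V_2\supseteq\ldots$.

\begin{lemme}\label{convex}
The norm $\norm\cdot$ is uniformly convex with modulus of power type $q$.
Moreover, if $x_1<\ldots<x_N$ and $N\leq N_l$, then
\begin{equation}\label{lr}
\frac12\Big(\sum_k\norm{x_k}_{l+1}^r\Big)^{1/r}\leq
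\Big\|\sum_kx_k\Big\|_{l+1}\leq2\Big(\sum_k\norm{x_k}_{l+1}^r\Big)^{1/r}.
\end{equation}
\end{lemme}

\begin{proof}
We work in $E_I$ for a fixed finite set $I$. Let $I_1,\ldots,I_N$ be disjoint
subsets of $I$ and consider the maps $x\mapsto(1_{I_k}x)_k$ and
$(y_k)_k\mapsto\sum_k1_{I_k}y_k$ between $E_I$ and $\ell_r^N(E_I)$. They are
contractions for $\norm\cdot_\om$ and have norm at most $N$ for every regular
norm. Let $K_j$ be the maximum of $1$ and their norms with respect to
$\norm\cdot_j$. Interpolation gives $K_j\leq N^{\eps_j}K_{j+1}$, while $K_j\to1$
by (\ref{limit}). Hence $K_{l+1}\leq\prod_{j>l}N_{j-1}^{\eps_j}\leq2$, which
proves (\ref{lr}).

Consider now $A(x,y)=(x+y,x-y)$. For any norm on $E_I$, this has norm at most $2$
on $\ell_\infty^2(E_I)$. By Clarkson's inequality, it has norm at most
$2^{1-1/t}$ on $\ell_t^2(E_I,\norm\cdot_\om)$ when $t=r$ and thus, by
interpolation, for all $t\geq r$. Define $t_j$ by
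$\frac1{t_j}=\frac1r\prod_{i\geq j}(1-\eps_i)$, and let $C_j\geq1$ be least such
that $A$ has norm at most $C_j2^{1-1/t_j}$ on $\ell_{t_j}^2(E_I,\norm\cdot_j)$.
Interpolating between $\ell^2_{t_{j+1}}(E_I,\norm\cdot_{j+1})$ and
$\ell_\infty^2(E_I,\tnorm\cdot_j)$, we get $C_j\leq C_{j+1}$. Since $C_j\to1$ by
(\ref{limit}), it follows that $C_1=1$. So, with $t=t_1\leq q$,
$$
\Big\|\frac{x+y}2\Big\|^t+\Big\|\frac{x-y}2\Big\|^t\leq
\frac{\norm x^t+\norm y^t}2,
$$
which gives the first assertion.
\end{proof}

\begin{lemme}\label{strip}
\begin{itemize}
\item[(a)] If $p\leq\min\supp x$ and $(f_i)$ is $j$-admissible, then both
$\sum_i[f_i,x]$ and $\norm x_j$ are at most $\norm x_{j+1}+N_j\norm x_p$.
\item[(b)] If $l<x$, then $\norm x\leq\norm x_l+2N_{l-1}\norm x_{l+1}$.
\item[(c)] If $(f_i)$ is $j$-legal, then $c_j\sum_if_i\in V_j$. In particular,
$W_l\subseteq V_l$.
\end{itemize}
\end{lemme}

\begin{proof}
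(a) The first $f_i$ whose support meets that of $x$ contributes at most $\norm
x_{j+1}$, and all later $f_i$ belong to $V_p$. This bounds $\sum_i[f_i,x]$ for
every $j$-admissible sequence, and hence also $\tnorm x_j$ and $\norm x_j$.

(b) Apply (a) with $p=l+1$ and $j=1,\ldots,l-1$.

(c) Let $f=\sum_if_i$. Then $|f(x)|\leq\tnorm x_j$, and
$|f(x)|\leq2N_j^{1/r'}\norm x_{j+1}$ by (\ref{lr}) and H\"older's inequality.
Interpolating, $|f(x)|\leq2N_j^{(1-\eps_j)/r'}\norm x_j=\norm x_j/c_j$.
\end{proof}

By an {\em $l$-vector} we mean a vector $\frac1{3\mu_l}(x_1+\ldots+x_{N_l})$,
where $l<x_1<\ldots<x_{N_l}$ and $\norm{x_i}\leq1$ for all $i$.

\begin{lemme}\label{pure}
If $z$ is an $l$-vector, then $\norm z\leq1$. If moreover $g\in W_k$ with $k\neq
l$, then $[g,z]\leq1/m_{\min(k,l)}$.
\end{lemme}

\begin{proof}
Let $y=3\mu_lz=\sum_ix_i$. By (\ref{lr}), $\norm y_{l+1}\leq2N_l^{1/r}$, so
$\norm z_{l+1}\leq1/m_l$. If $(f_s)$ is $l$-admissible, the supports of $f_s$
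and $x_i$ meet for at most $2N_l$ pairs $(s,i)$, and $[f_s,x_i]\leq1$ for each of
them. Thus $\tnorm y_l\leq2N_l$ and
$$
\norm y_l\leq(2N_l^{1/r})^{1-\eps_l}(2N_l)^{\eps_l}=2\mu_l.
$$
Lemma \ref{strip}(b) now gives $\norm
y\leq2\mu_l+4N_{l-1}N_l^{1/r}\leq3\mu_l$.

If $k>l$, then $g\in V_{l+1}$ and so $[g,z]\leq1/m_l$. If $k<l$, then Lemma
\ref{strip}(a), with $p=l+1$, gives $[g,z]\leq
c_k(1+N_k/m_l)\leq2c_k\leq1/m_k$.
\end{proof}

\section{Operators preserve orthogonality}
From now on, all vectors, functionals and multipliers are real, and $U$ denotes
the completion of the real part of $E$ under $\norm\cdot$. It is uniformly
convex and $(F_n)$ is a $1$-unconditional decomposition of it. In particular,
bounded block sequences are weakly null. By (\ref{limit}), the norm induced on
$F_n$ is that of $\ell_r(\Lambda_n)$. The notations $f\cdot x$ and $[f,x]$ extend
to $f\in U^*$ and $x\in U$.

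For the next two lemmas, fix finite intervals $I_1<I_2<\ldots$ and a
non-principal ultrafilter $\ku U$ on $\N$. All sequences are bounded and have
their $i$th term supported in $I_i$, and all limits in $i$ are taken along $\ku
U$. We call a sequence of functionals $(h_i)$ {\em good} if there is a constant
$C$ such that, for every $p$, we have $h_i\in CV_p$ for $\ku U$-almost all $i$.
The good sequences form a vector space, which is stable under termwise
application of uniformly bounded multipliers.

\begin{lemme}\label{dense}
For every sequence of functionals $(f_i)$ and every $\tau>0$, there is a good
sequence $(h_i)$ with $\lim_i\norm{f_i-h_i}\leq\tau$.
\end{lemme}

\begin{proof}
The ultraproduct of the spaces $E_{I_i}$ is uniformly convex, so it is reflexive
and its dual is the ultraproduct of the duals. It therefore suffices to show that
$\lim_i\norm{x_i}=0$ whenever $(x_i)$ is annihilated by all good sequences.

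The numbers $a_p=\lim_i\norm{x_i}_p$ decrease to some $a\geq0$. Suppose that
$a>0$. Let $p_i$ be the largest $p\leq i$ with $\norm{x_i}_p\geq a/2$, or $1$ if
there is none. Then $\lim_ip_i=\infty$. Choosing $h_i\in V_{p_i}$ with
$h_i(x_i)=\norm{x_i}_{p_i}$, we obtain a good sequence that does not annihilate
$(x_i)$. So $a=0$. But Lemma \ref{strip}(a) shows that $a_j\leq a_{j+1}+N_ja_p$
for all $j$ and $p$. Letting $p\to\infty$, we see that $(a_j)$ is constant, and
hence $a_1=0$.
\end{proof}

\begin{lemme}\label{exact}
Suppose $x_i$, $w_i$ and $f_i$ have norm at most $1$ and satisfy
$\lim_i[f_i,x_i]=0$ and $\lim_i[f_i,w_i]>0$. Then there is a good sequence
$(h_i)$ with $\lim_i[h_i,x_i]=0$ and $\lim_i[h_i,w_i]>0$.
\end{lemme}

\begin{proof}
Let $\nu_i=|f_i\cdot w_i|$ and $\delta=\lim_i\nu_i(\N)$. Pick a good sequence
$(g_i)$ with $\lim_i\norm{f_i-g_i}\leq\delta/8$ and set, for $\eta>0$,
$$
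A_i(\eta)=\{n\in\supp\nu_i\mid|g_i\cdot x_i|\geq\eta\nu_i\text{ at }n\}.
$$

Assume first that $\lim_i\nu_i(A_i(\eta))<\delta/2$ for all $\eta>0$. We can then
choose $\eta_i>0$ with $\lim_i\eta_i=0$ and
$\lim_i\nu_i(A_i(\eta_i))\leq\delta/2$. Let $h_i$ be the restriction of $g_i$ to
$\supp\nu_i\setminus A_i(\eta_i)$. Then $[h_i,x_i]\leq\eta_i$ and
$\lim_i[h_i,w_i]\geq\delta/2-\delta/8$, as required.

Assume instead that $\lim_i\nu_i(A_i(\eta))\geq\delta/2$ for some $\eta>0$. Put
$\kappa=\delta/16$ and $\tau=\frac\delta8\min(1,\kappa\eta)$, and pick a second
good sequence $(g_i')$ with $\lim_i\norm{f_i-g_i'}\leq\tau$. So
$\lim_i[g_i',x_i]\leq\tau$. Let $B_i$ be the subset of $A_i(\eta)$ on which
$|g_i'\cdot x_i|\leq\kappa|g_i\cdot x_i|$. On $A_i(\eta)\setminus B_i$ we have
$\kappa\eta\nu_i\leq|g_i'\cdot x_i|$, whence $\lim_i\nu_i(B_i)\geq3\delta/8$. The
functionals
$$
h_i=1_{B_i}\Big(g_i'-\frac{g_i'\cdot x_i}{g_i\cdot x_i}\,g_i\Big)
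$$
form a good sequence, since the quotient is bounded by $\kappa$ on $B_i$. They
satisfy $h_i\cdot x_i=0$ and
$\lim_i[h_i,w_i]\geq3\delta/8-\tau-2\kappa\geq\delta/8$.
\end{proof}

\begin{thm}\label{rigid}
Let $Y\subseteq U$ be a closed subspace and $T\colon Y\to U$ a bounded operator.
Suppose $(y_i)$ is weakly null in $Y$, $(f_i)$ is bounded in $U^*$ and
$[f_i,y_i]\to0$. Then $f_i(Ty_i)\to0$.
\end{thm}

\begin{proof}
Suppose not. We may assume that $y_i$, $Ty_i$ and $f_i$ have norm at most $1$ and
that $\inf_i|f_i(Ty_i)|>0$. After passing to a subsequence, there are intervals
$I_1<I_2<\ldots$ such that $x_i=1_{I_i}y_i$ and $w_i=1_{I_i}Ty_i$ are within
$2^{-i}$ of $y_i$ and $Ty_i$ respectively, and $\inf_i\norm{x_i}>0$. As $(x_i)$
is $1$-unconditional, there is a constant $K$ such that
\begin{equation}\label{dom}
\Big\|\sum_ia_iw_i\Big\|\leq K\Big\|\sum_ia_ix_i\Big\|
\end{equation}
for all finitely supported $(a_i)$.

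Apply Lemma \ref{exact} to $x_i$, $w_i$ and $1_{I_i}f_i$. Multiply the resulting
functionals by suitable signs on each block and by a constant, pass to a
subsequence, and perturb slightly. We obtain $\gamma>0$ and functionals $h_i$
with rational coordinates, supported in $I_i$, such that
$$
h_i\in V_{p_i}\text{ with }p_i\geq\max(i,\max I_{i-1}),\qquad
[h_i,x_i]\to0,\qquad h_i(w_i)\geq\gamma.
$$
If $l$ is even and $J$ is a set of $N_l$ integers larger than $l$, then
$(h_i)_{i\in J}$ is $l$-admissible. Setting
$$
g=c_l\sum_{i\in J}h_i,\qquad z=\frac1{3\mu_l}\sum_{i\in J}x_i,\qquad
v=\frac1{3\mu_l}\sum_{i\in J}w_i,
$$
we see that $g\in Q\cap W_l$, that $z$ is an $l$-vector and that
$g(v)\geq\gamma/6$. Moreover, $[g,z]$ is as small as we wish when $\min J$ is
large.

Now fix an odd number $j$. Using successive sets $J$, choose recursively such
triples $(g_t,z_t,v_t)$ for $t=1,\ldots,N_j$, with parameters
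$l_t=\sigma(j,g_1,\ldots,g_{t-1})$ and with $[g_t,z_t]\leq1/N_j$. Put
$z=\sum_tz_t$ and $v=\sum_tv_t$. Since $g_t\in W_{l_t}\subseteq V_{l_t}$, the
sequence $(g_t)$ is $j$-legal. So, by Lemma \ref{strip}(c),
\begin{equation}\label{lower}
\norm v\geq c_jN_j\frac\gamma6=\frac\gamma{12}m_jN_j^{1/r}.
\end{equation}

To estimate $z$, let $(g_s')$ be any $j$-legal sequence and put
$k_s=\sigma(j,g_1',\ldots,g_{s-1}')$. We claim that
$\sum_{s,t}[g_s',z_t]\leq3$. All $k_s$ and $l_t$ exceed $j$. By Lemma \ref{pure},
the pairs with $k_s\neq l_t$ therefore contribute at most $N_j^2/m_{j+1}\leq1$ in
total. If $k_s=l_t$, then, as $\sigma$ is injective, $s=t$ and $g_u'=g_u$ for all
$u<s$. The last such pair contributes at most $\norm{z_t}\leq1$. All the earlier
ones have $g_s'=g_s$ and contribute at most $1/N_j$ each. This proves the claim.

By (\ref{lr}), $\norm z_{j+1}\leq2N_j^{1/r}$, and so $\norm z_j\leq\tnorm
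z_j\leq3N_j^{1/r}$ by the claim. Lemma \ref{strip}(b) then gives $\norm
z\leq6N_{j-1}N_j^{1/r}$. But $\norm v\leq K\norm z$ by (\ref{dom}). Comparing
with (\ref{lower}), we find $\gamma N_{j-1}^3\leq\gamma m_j\leq72KN_{j-1}$, which
is false for large $j$.
\end{proof}

\section{Operators on wide subspaces are diagonal plus compact}
Theorem \ref{rigid} says, roughly, that $Ty$ is close to $Dy$ for a multiplier
$D$ depending on $y$. We now remove the dependence on $y$. The difficulty is that
the subspaces we have in mind are not invariant under multipliers, so their
vectors cannot be cut into pieces.

\begin{lemme}\label{eigen}
For all $k\geq0$ and $\eps>0$, there is an integer $d(k,\eps)$ with the following
property. Let $F$ be a finite dimensional real normed space, $H\subseteq F$ a
subspace of codimension at most $k$ and dimension at least $d(k,\eps)$, and
$\Delta\colon H\to F$ a linear contraction. Then there are a non-zero subspace
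$L\subseteq H$, real numbers $\lambda,\beta$ and an operator $S\colon L\to L$
such that
$$
S^2=-\beta^2\,{\rm Id}\qquad\text{and}\qquad
\norm{\Delta|_L-\lambda\,{\rm Id}-S}\leq\eps.
$$
\end{lemme}

\begin{proof}
Otherwise, take counterexamples $\Delta_d\colon H_d\to F_d$ with $\dim
H_d\to\infty$ and let $\Delta\colon H\to F$ be an ultraproduct of these. Then $H$
is infinite dimensional and has finite codimension in $F$. Extend $\Delta$ to an
operator on $F$, complexify, and let $\zeta=\lambda+i\beta$ be a boundary point
of the essential spectrum. The operator $\Delta-\zeta$ is a limit of Fredholm
operators without being Fredholm. By stability of the index, it is not
semi-Fredholm, and so it is not bounded below on the complexification of $H$.

Choose for each $d$ a unit vector of the complexification of $H_d$ at which
$\Delta_d-\zeta$ has least norm. These represent a non-zero vector $u+iv$, with
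$u,v\in H$, in the kernel of $\Delta-\zeta$. The real span of $u$ and $v$ is
invariant under $\Delta$, and $(\Delta-\lambda)^2=-\beta^2$ on it. Lifting a
basis of this span to $H_d$ and copying the matrix of $\Delta-\lambda$, we obtain
$L$ and $S$ as required for almost all $d$, which is a contradiction.
\end{proof}

The next lemma is a form of Lozanovskii's theorem \cite{loz}. We recall the
usual proof.

\begin{lemme}\label{factor}
Let $L_n\subseteq F_n$ be non-zero subspaces and let $\nu\geq0$ be finitely
supported. Then there are $u\in\sum_{n\in\supp\nu}L_n$ and $g\in U^*$ with
$\norm u\leq1$, $\norm g\leq\nu(\N)$ and $g\cdot u=\nu$.
\end{lemme}

\begin{proof}
Let $n$ range over $\supp\nu$ and fix unit vectors $v_n\in L_n$. Let $a$ maximise
$\prod a_n^{\nu_n}$ on the convex set of those $a\geq0$ with $\norm{\sum
a_nv_n}\leq1$. Then all $a_n$ are positive. Differentiating the logarithm in the
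direction of another point $b$ of this set gives $\sum\nu_nb_n/a_n\leq\nu(\N)$.
So, by unconditionality, $v_n\mapsto\nu_n/a_n$ defines a functional of norm at
most $\nu(\N)$ on the span of the $v_n$. Let $g$ be a Hahn--Banach extension of
it and $u=\sum a_nv_n$.
\end{proof}

\begin{defi}
A closed subspace $X\subseteq U$ is {\em wide} if, for every $n$, it contains a
subspace $H_n\subseteq F_n$ with $\dim H_n\geq d(\dim F_n/H_n,2^{-n})$.
\end{defi}

\begin{thm}\label{diagonal}
If $X\subseteq U$ is wide and $T\colon X\to U$ is bounded, there is a multiplier
$D$ such that $T-D|_X$ is compact.
\end{thm}

\begin{proof}
We can suppose $\norm T\leq1$. Let $H\subseteq X$ be the closed span of the $H_n$
and, for finitely supported $x\in H$, put $\Delta x=\sum_n1_{\{n\}}Tx_n$.
Averaging over signs shows that $\Delta$ extends to a contraction $H\to U$.

We first check that $T|_H-\Delta$ is compact. If $x\in H$ and $f$ are finitely
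supported and $A$ is a uniformly random subset of $\supp x\cup\supp f$, then
$$
f(Tx-\Delta x)=4\,\mathbb E\big[(1_{\N\setminus A}f)(T1_Ax)\big].
$$
If $T|_H-\Delta$ were not compact, it would be bounded away from $0$ on a
normalised block sequence $(x_i)$ of $H$. The formula would then provide
functionals $f_i$ of norm at most $1$ and sets $A_i$ with $(1_{\N\setminus
A_i}f_i)(T1_{A_i}x_i)$ bounded away from $0$, contrary to Theorem \ref{rigid}.

Apply Lemma \ref{eigen} to $\Delta|_{H_n}\colon H_n\to F_n$, with $\eps=2^{-n}$,
to get $L_n$, $\lambda_n$, $\beta_n$ and $S_n$. The complex eigenvalues of
$\lambda_n+S_n$ have real part $\lambda_n$, so $|\lambda_n|\leq2$. Let
$D=(\lambda_n)$ and $R=T-D|_X$, and let $L$ be the closed span of the $L_n$. As
the errors $2^{-n}$ are summable, $S=\bigoplus_nS_n$ is bounded on $L$ and
$R|_L-S$ is compact.

Next we check that $S$ is compact. Let $(x_i)$ be a normalised block sequence in
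$L$ and let $f_i$ be a norm one functional norming $Sx_i$. Put $a_i=f_i\cdot
x_i$, $b_i=f_i\cdot Sx_i$ and $\rho_i=|a_i|+|b_i|$. With the convention $0/0=0$,
the vectors
$$
y_i=\frac{b_i}{\rho_i}\,x_i-\frac{a_i}{\rho_i}\,Sx_i
$$
form a bounded block sequence in $L$ with $f_i\cdot y_i=0$. So $f_i(Sy_i)\to0$ by
Theorem \ref{rigid}. On the other hand, writing $\beta=(\beta_n)$, we have
$f_i\cdot Sy_i=(b_i^2+\beta^2a_i^2)/\rho_i$. Hence, by the Cauchy--Schwarz
inequality,
$$
\norm{Sx_i}^2\leq\rho_i(\N)\,f_i(Sy_i)\leq(1+\norm S)f_i(Sy_i)\to0.
$$
Thus $S$ is compact, and therefore so is $R|_L$.

It remains to pass from $L$ to $X$. Suppose that $R$ is not compact. Since $X$ is
reflexive, there are $\delta>0$, a weakly null sequence $(x_i)$ in the unit ball
of $X$ and a block sequence $(f_i)$ in the unit ball of $U^*$ such that
$\nu_i=|f_i\cdot Rx_i|$ satisfies $\nu_i(\N)\geq\delta$. Lemma \ref{factor} gives
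a bounded block sequence $(u_i)$ in $L$ and a bounded sequence $(g_i)$ in $U^*$
with $g_i\cdot u_i=\nu_i$.

\begin{souslemme}
If $(h_i)$ is bounded in $U^*$ and $|h_i\cdot u_i|\geq\nu_i$ for all $i$, then
$\min(\nu_i,|h_i\cdot Rx_i|)$ tends to $0$ in $\ell_1$.
\end{souslemme}

\begin{proof}
Fix $M>0$ and let $B_i$ be the subset of $\supp\nu_i$ on which $|h_i\cdot
x_i|\leq M\nu_i$. Then $\nu_i(\N\setminus B_i)\leq\norm{h_i}/M$. The vectors
$$
u_i'=1_{B_i}\frac{h_i\cdot x_i}{h_i\cdot u_i}\,u_i
$$
form a bounded block sequence in $L$, so $\norm{Ru_i'}\to0$. Also
$y_i=x_i-u_i'$ is weakly null in $X$, and $h_i\cdot y_i$ vanishes on $B_i$. Apply
Theorem \ref{rigid} to $R$, $(y_i)$ and the functionals $1_{B_i}\,{\rm
sign}(h_i\cdot Ry_i)\,h_i$. We find that $1_{B_i}|h_i\cdot Ry_i|$ tends to $0$ in
$\ell_1$, and hence so does $1_{B_i}|h_i\cdot Rx_i|$. The upper limit of the
$\ell_1$-norms in the statement is therefore at most $\sup_i\norm{h_i}/M$, and
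$M$ was arbitrary.
\end{proof}

Choose multipliers $D_i$ with entries $\pm1$ such that $D_i(f_i\cdot u_i)\geq0$.
Then the sublemma applies both to $(g_i)$ and to $h_i=f_i+D_ig_i$. But
$\nu_i=|f_i\cdot Rx_i|\leq|h_i\cdot Rx_i|+|g_i\cdot Rx_i|$, and so
$$
\nu_i\leq\min(\nu_i,|h_i\cdot Rx_i|)+\min(\nu_i,|g_i\cdot Rx_i|).
$$
It follows that $\nu_i(\N)\to0$, contradicting $\nu_i(\N)\geq\delta$.
\end{proof}

\section{A wide subspace with the scalar-plus-compact property}\label{final}
We now specify the sets $\Lambda_n$. Let $\Gamma_n$ be the group $(\mathbb
Z/2\mathbb Z)^{n+2}$ and let $\Lambda_n$ consist of $\Gamma_n$ together with
$d(2^{n+2},2^{-n})$ further points. Let $H_n\subseteq F_n$ be the space of
functions vanishing on $\Gamma_n$. The characters of $\Gamma_n$ take the values
$\pm1$, and we view them as elements of $F_n$ vanishing outside $\Gamma_n$. For
such a character $\chi$ and $x\in U$, put
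$$
\langle x,\chi\rangle=\frac1{|\Gamma_n|}\sum_{a\in\Gamma_n}x(a)\chi(a).
$$

The following choice of characters, and the computation in Lemma \ref{trace},
are those of Davie \cite{davie}, adapted to real scalars. There is a constant $C$
such that, for every $n$, we can find $3\cdot2^n$ distinct characters $\chi^n_k$
($k\leq2^n$) and $\psi^n_k$ ($k\leq2^{n+1}$) of $\Gamma_n$, and signs $s^n_k$
($k\leq2^n$), satisfying
\begin{align}
\Big|2\sum_{k\leq2^n}\chi^n_k(a)-\sum_{k\leq2^{n+1}}\psi^n_k(a)\Big|
&\leq Cn2^{n/2}&&(a\in\Gamma_n),\label{davie1}\\
\Big|\sum_{k\leq2^n}s^n_k\psi^{n-1}_k(b)\chi^n_k(a)\Big|
&\leq Cn2^{n/2}&&(n\geq2,\ a\in\Gamma_n,\ b\in\Gamma_{n-1}).\label{davie2}
\end{align}
Indeed, take $2^n$ disjoint triples of characters and, independently and
uniformly in each triple, select one member to be a $\chi$ and the two others to
be $\psi$'s. For fixed $a$, the expression in (\ref{davie1}) is a sum of $2^n$
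independent centred variables bounded by $4$. By Hoeffding's inequality,
(\ref{davie1}) fails at $a$ with probability at most $2\exp(-C^2n^2/32)$. So, for
$C$ large, some selection works for all $a$. Once the characters are fixed,
random signs give (\ref{davie2}) in the same way.

For $n\geq2$ and $k\leq2^n$, set
$$
e^n_k=\psi^{n-1}_k+s^n_k\chi^n_k\in F_{n-1}\oplus F_n,
$$
and let $X$ be the closed subspace of $U$ spanned by all the $e^n_k$ and all the
$H_n$. Then $X$ is wide and infinite dimensional. By orthogonality of characters,
the identity
\begin{equation}\label{link}
s^n_k\langle x,\chi^n_k\rangle=\langle x,\psi^{n-1}_k\rangle
\end{equation}
holds for each of the spanning vectors $x$, and hence for all $x\in X$. For an
operator $T\colon X\to U$ and $n\geq2$, define
$$
{\rm tr}_n(T)=2^{-n}\sum_{k\leq2^n}s^n_k\langle Te^n_k,\chi^n_k\rangle.
$$

\begin{lemme}\label{trace}
Let $T\colon X\to U$ be bounded.
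\begin{itemize}
\item[(a)] If $T$ is the restriction of a multiplier $(\lambda_n)$, then ${\rm
tr}_n(T)=\lambda_n$.
\item[(b)] If $T$ is compact, then ${\rm tr}_n(T)\to0$.
\item[(c)] If $T(X)\subseteq X$, then ${\rm tr}_n(T)$ converges.
\end{itemize}
\end{lemme}

\begin{proof}
Part (a) is immediate. For (b), note that $|\langle
x,\chi^n_k\rangle|\leq|\Gamma_n|^{-1/r}\norm x$. The vectors
$|\Gamma_n|^{-1/r}e^n_k$ have norm at most $2$ and are supported in $\{n-1,n\}$.
So their images under a compact operator tend to $0$ as $n\to\infty$, uniformly
in $k$.

For (c), use (\ref{link}) to rewrite ${\rm tr}_{n+1}(T)$ in terms of the
$\psi^n_k$. This gives
$$
{\rm tr}_{n+1}(T)-{\rm tr}_n(T)=\frac1{|\Gamma_n|}\sum_{a\in\Gamma_n}(T\phi_a)(a),
$$
where
$$
\phi_a=2^{-n-1}\sum_{k\leq2^{n+1}}\psi^n_k(a)e^{n+1}_k
-2^{-n}\sum_{k\leq2^n}s^n_k\chi^n_k(a)e^n_k\in X.
$$
The function $\phi_a$ vanishes outside
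$\Gamma_{n-1}\cup\Gamma_n\cup\Gamma_{n+1}$, and
$$
\phi_a(b)=\begin{cases}
-2^{-n}\sum_ks^n_k\psi^{n-1}_k(b)\chi^n_k(a)&\text{if }b\in\Gamma_{n-1},\\[2pt]
2^{-n-1}\big(\sum_k\psi^n_k(a+b)-2\sum_k\chi^n_k(a+b)\big)&\text{if }b\in\Gamma_n,\\[2pt]
2^{-n-1}\sum_ks^{n+1}_k\psi^n_k(a)\chi^{n+1}_k(b)&\text{if }b\in\Gamma_{n+1}.
\end{cases}
$$
By (\ref{davie1}) and (\ref{davie2}), all these values are $O(n2^{-n/2})$.
Adding up the $\ell_r$-norms on the three blocks, we get
$\norm{\phi_a}=O(n2^{n/r-n/2})$ uniformly in $a$. Since
$|(T\phi_a)(a)|\leq\norm T\norm{\phi_a}$ and $r>2$, the differences ${\rm
tr}_{n+1}(T)-{\rm tr}_n(T)$ are absolutely summable.
\end{proof}

\begin{thm}\label{main}
For every $q>2$, over either the real or the complex field, there is an infinite
dimensional Banach space $X$ such that
\begin{itemize}
\item[(a)] every bounded operator on $X$ has the form $\lambda\,{\rm Id}+K$, with
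$\lambda$ a scalar and $K$ compact,
\item[(b)] $X$ is a subspace of a space with a $1$-unconditional finite
dimensional decomposition, which is uniformly convex with modulus of power type
$q$,
\item[(c)] $X$ is isomorphic to a subspace of a reflexive space with an
unconditional basis, and also to a quotient of such a space.
\end{itemize}
\end{thm}

\begin{proof}
Consider first the real space $X\subseteq U$ defined above, for which (b) follows
from Lemma \ref{convex}. Let $T\colon X\to X$ be bounded. By Theorem
\ref{diagonal}, there is a multiplier $D=(\lambda_n)$ such that $T-D|_X$ is
compact. By Lemma \ref{trace}(a) and (b), ${\rm tr}_n(T)-\lambda_n\to0$. So, by
Lemma \ref{trace}(c), $(\lambda_n)$ converges to some $\lambda$. The blocks $F_n$
being finite dimensional, $D-\lambda\,{\rm Id}$ is compact on $U$. Hence
$T-\lambda\,{\rm Id}$ is compact, which proves (a).

Every space with an unconditional finite dimensional decomposition embeds into a
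space with an unconditional basis \cite[Theorem 1.g.5]{LT}. And a separable
reflexive space that embeds into a space with an unconditional basis is
isomorphic both to a subspace and to a quotient of reflexive spaces with
unconditional bases \cite{JZ}; the statement for subspaces goes back to
\cite{FJT}. This gives (c).

For complex scalars, take $X+iX$ inside the completion of the complex space $E$.
Then (b) still follows from Lemma \ref{convex}, and (c) passes to
complexifications. Every complex linear operator on $X+iX$ has the form
$T_1+iT_2$ with $T_1$ and $T_2$ operators on $X$, so (a) holds too.
\end{proof}

The compact operators form a complemented hyperplane in the space of bounded
operators on $X$. So the approximation hypothesis cannot be removed from Feder's
theorem quoted in the introduction, and $X$ fails the approximation property. On
the other hand, every normalised weakly null sequence in $X$ has a
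$(1+\eps)$-unconditional subsequence for every $\eps>0$. Also, by (c), neither
$X$ nor $X^*$ has a hereditarily indecomposable subspace.

The embedding in (c) does not preserve the uniform convexity of the ambient
space. We do not know whether a superreflexive space with an unconditional basis
can have a subspace with the scalar-plus-compact property.

\end{document}
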